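\documentclass[reqno,a4paper,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{hyp}[thm]{Hypotheses}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\Gt}{\widetilde G}
\newcommand{\Id}{\operatorname{I}}
\newcommand{\Tr}{\operatorname{Trace}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ct}{\mathscr C^\theta}
\newcommand{\scal}[2]{\langle #1,#2\rangle}
\allowdisplaybreaks

\begin{document}

\title[The critical H\"older exponent for pathwise uniqueness]
{The critical H\"older exponent for pathwise uniqueness of stochastic evolution equations}
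\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a formula for the critical H\"older exponent of the drift in semilinear stochastic
evolution equations with additive noise. The exponent $\theta_*$ is defined by an integral test
of Osgood type which involves only the linear part of the equation. Under a standard smoothing
condition, and for an arbitrary strongly continuous semigroup, there is a pathwise unique strong
solution for every bounded $\theta$-H\"older drift with $\theta>\theta_*$. If the semigroup is
analytic, or if the drift may act in all directions, then for every $\theta<\theta_*$ two copies
of the linear system can be coupled by a time-dependent $\theta$-H\"older drift so that the
equation is well posed in law and has no strong solution. We find $\theta_*=2/3$ for damped wave
and beam equations, and $\theta_*=(2p-1)^+/(2p+2)$ for the heat equation on the circle with white
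noise of intensity $|\sin\xi|^p$, $0<p<1$.
\end{abstract}

\keywords{pathwise uniqueness; regularization by noise; critical H\"older exponent; Osgood
criterion; stochastic damped wave equation; stochastic heat equation}
\subjclass[2020]{60H15, 60H50}
\maketitle

\section{Introduction}

This paper determines how much H\"older regularity of the drift is needed for pathwise uniqueness
of the mild solutions to
\begin{equation}\label{SDE}
\begin{cases}
dX(t)=AX(t)\,dt+\Gt b(t,X(t))\,dt+G\,dW(t), & t\in[0,1],\\
X(0)=x\in H.
\end{cases}
\end{equation}
The spaces $H,U,E$ are real separable Hilbert spaces, $A$ generates a strongly continuous
semigroup on $H$, the operators $G:U\to H$ and $\Gt:E\to H$ are bounded, and $W$ is a cylindrical
Wiener process on $U$. The function $b:[0,1]\times H\to E$ is bounded, measurable in time and
$\theta$-H\"older continuous in space.

In finite dimension, a nondegenerate Brownian noise gives pathwise uniqueness for all bounded
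measurable drifts, by the theorems of Zvonkin \cite{Zv} and Veretennikov \cite{Ver}. A degenerate
noise requires some regularity: for kinetic equations $\theta>2/3$ is sufficient, see
\cite{CdR,CHM}. In infinite dimension, Da Prato and Flandoli \cite{DF} treated H\"older drifts
for self-adjoint $A$, and \cite{DFPR} covers measurable drifts for almost every initial datum.
Wave and beam equations with a drift in the range of $G$ are studied in \cite{AMP,MP}.

Our starting point is the work of Addona and Bignamini \cite{AB}, who gave a common treatment of
heat and damped equations. Let $Q_t$ be the covariance of the stochastic convolution and let
$\Gamma_t=Q_t^{-1/2}e^{tA}$. Their main assumption is
\begin{equation}\label{ABcond}
\int_0^1\|\Gamma_t\|^{1-\theta}\|\Gamma_t\Gt\|\,dt<\infty .
\end{equation}
They also need an analytic semigroup, an orthogonal decomposition into finite-dimensional
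invariant subspaces, and either a Hilbert--Schmidt noise or a summability condition on the
components of the drift. For self-adjoint $A$ and $G=(-A)^{-\gamma/2}$, the summability condition
was removed by Addona, Bignamini, Orrieri and Scarpa \cite{ABOS} and by Anzeletti, Butkovsky,
Gerencs\'er and Shaposhnikov \cite{ABGS}. The latter paper treats $\gamma<3$, and requires
$\theta>\gamma/(1+\gamma)$ when $\gamma\le1$.

These are all sufficient conditions. Matching counterexamples have appeared recently for
particular models. Hess-Childs and Rowan \cite{HR} proved that the known thresholds are sharp for
planar equations with Brownian or fractional Brownian noise. Lu, Yang and Li \cite{LYL} found the
threshold for the one-dimensional heat equation with white noise and a drift of the form
$(-\Delta)^\gamma f$. As far as we know, no criterion was available which identifies the
threshold for a general linear part.

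We attach to every triple $(A,G,\Gt)$ a number $\theta_*\in[0,1]$, see Definition
\ref{def:theta}, and prove that it is the threshold (Theorem \ref{thm:main}). The result holds
for each linear system in a class which contains all those of \cite{AB}. Its main features are
the following.
\begin{itemize}
\item For $\theta>\theta_*$ we obtain strong existence and pathwise uniqueness. The only
assumption, besides $\Tr Q_1<\infty$, is the integrability of $\|Q_t^{-1/2}e^{tA}\Gt\|$.
Analyticity, compactness, spectral structure and summability are not needed.
\item For $\theta<\theta_*$ we construct a drift, coupling two copies of the given system, for
which the solution is unique in law but is not a function of the noise. In the models below no
doubling is needed.
\item For damped wave and beam equations the threshold is $2/3$ in the whole range of damping and
noise parameters considered in \cite{AB}, and also for weaker dampings, for which the semigroup
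is not analytic (Theorem \ref{thm:damped}).
\item For the heat equation with $G=(-A)^{-\gamma/2}$ and $\gamma<1$ the threshold is $0$. For
white noise of intensity $|\sin\xi|^p$ on the circle it is $(2p-1)^+/(2p+2)$ (Theorem
\ref{thm:heat}). When $\gamma=p$, the norm $\|\Gamma_t\|$ has the same order in the two models.
Hence no condition on the orders of $\|\Gamma_t\|$ and $\|\Gamma_t\Gt\|$, such as
\eqref{ABcond}, can characterize pathwise uniqueness.
\end{itemize}

The proof of uniqueness does not use the It\^o--Tanaka trick. We split the difference of two
drifts into martingale increments, as in McLeish's theory of mixingales \cite{McL} and in L\^e's
stochastic sewing \cite{Le}, and close the estimate in a weighted space $L^2(dt\otimes\Pp)$. The
use of sewing and of inf-convolutions in this problem comes from \cite{ABGS}. For the converse we
take from \cite{HR} the idea of a random drift which separates trajectories at the central limit
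rate, one scale after another. What is new is a single quantity which governs both arguments, and
a way to extract the separating drift from it for a general linear system.

The result has some limits. We do not decide the case $\theta=\theta_*$ in general, and our
counterexamples depend on time. The range $\gamma\ge1$ of \cite{ABGS} and the unbounded drifts of
\cite{ABOS,LYL} lie outside our setting. Neither the integrability assumption nor the second copy
can be omitted from the general statement, see Subsection \ref{sub:counter}.

Section \ref{sec:not} contains the notation and Section \ref{sec:main} the hypotheses and the
statements, which are proved in Section \ref{sec:proofs}. The examples are in Section
\ref{sec:appl}. Appendix \ref{app} collects the estimates for the Ornstein--Uhlenbeck semigroup
and an anti-concentration lemma.

\section{Notation}\label{sec:not}

Norms of vectors and operators are denoted by $\|\cdot\|$, and $c,C$ are positive constants which
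may change from line to line. For $\theta\in(0,1)$ and $f:H\to E$, the norm $\|f\|_\theta$ is the
sum of the supremum norm and the $\theta$-H\"older seminorm. The class $\Ct$ consists of the Borel
functions $b:[0,1]\times H\to E$ with $\sup_t\|b(t,\cdot)\|_\theta<\infty$. We set
$\D=\{1,\frac12,\frac14,\dots\}$. Filtrations satisfy the usual conditions,
$\E_s=\E[\,\cdot\,|\F_s]$, and $\E_s=\E_0$ for $s<0$. Conditional expectations which depend on a
parameter are taken jointly measurable.

We write $S(t)=e^{tA}$, $M=\sup_{t\le3}\|S(t)\|$ and
\[
Q_t=\int_0^tS(s)GG^*S(s)^*ds,\qquad
q_t(\ell)^2=\scal{Q_t\ell}{\ell}=\int_0^t\|G^*S(s)^*\ell\|^2ds .
\]
The number $\|Q_t^{-1/2}v\|=\sup\{\scal v\ell:q_t(\ell)\le1\}$ is finite exactly when
$v\in Q_t^{1/2}(H)$. It is the least $L^2(0,t;U)$-norm of a control $u$ which steers $y'=Ay+Gu$
from $0$ to $v$ in time $t$, see \cite[Appendix B]{DZ}. For $\tau,r>0$ we introduce the Hilbert
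norm
\begin{equation}\label{norm}
|v|_{\tau,r}:=\|(Q_\tau+r^2\Id)^{-1/2}v\|
=\max\{\scal v\ell:\ q_\tau(\ell)^2+r^2\|\ell\|^2\le1\}.
\end{equation}
In particular,
\begin{equation}\label{normbd}
|v|_{\tau,r}\le\min\{r^{-1}\|v\|,\ \|Q_\tau^{-1/2}v\|\}.
\end{equation}

We call $\Sigma=(A,G,\Gt)$ a \emph{linear system}. A direct sum of linear systems is obtained by
taking orthogonal sums of the spaces $H,U,E$ and block diagonal operators. Its components are
therefore driven by independent noises. We denote by $\Sigma^N$ the sum of $N$ copies of
$\Sigma$.

\section{Assumptions and main results}\label{sec:main}

The following conditions are in force for every linear system in the paper.

\begin{hyp}\label{h1}
The operator $A$ generates a strongly continuous semigroup, $G$ and $\Gt$ are bounded, $G$ is
injective, and $\Tr Q_1<\infty$.
\end{hyp}

Injectivity can always be achieved by replacing $U$ with $(\ker G)^\perp$. We fix a progressively
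measurable version of $W_A(t)=\int_0^tS(t-s)G\,dW(s)$ and set $Z(t)=S(t)x+W_A(t)$.

\begin{defn}
A \emph{weak solution} to \eqref{SDE} is a progressively measurable process $X$, on a filtered
probability space with a cylindrical Wiener process $W$, such that for every $t\in[0,1]$
\[
X(t)=Z(t)+\int_0^tS(t-s)\Gt b(s,X(s))\,ds,\qquad\Pp\text{-a.s.}
\]
It is \emph{strong} if it is adapted to the completed filtration of $W$. \emph{Pathwise
uniqueness} means that two weak solutions with the same filtration and the same $W$ are
modifications of each other. \emph{Uniqueness in law} means that the finite-dimensional
distributions of $(X,W)$ are the same for all weak solutions.
\end{defn}

We always take $X-Z$ continuous, so that the difference of two solutions has continuous paths.

\begin{defn}\label{def:theta}
The \emph{gain} of $\Sigma$ is the function
\begin{equation}\label{gain}
g(r,t)=\sup_{0<\tau\le t}\ \sup_{\|h\|_E\le1}
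\Big(\tau\int_t^{2t}|S(s)\Gt h|_{\tau,r}^2\,ds\Big)^{1/2},\qquad r,t\in(0,1].
\end{equation}
By \eqref{normbd} we have $g(r,t)\le Ct/r$. For any nonnegative function $g$ with such a bound we
set
\[
L_\theta(\eps)=1\vee\sup_{\eps\le r\le1}\ \sup_{0<t\le1}\frac{\log\big(r^\theta g(r,t)\big)}{t},
\qquad
\theta_*(g)=\inf\Big\{\theta\in(0,1]:\int_0^1\frac{d\eps}{\eps L_\theta(\eps)}=\infty\Big\}.
\]
When $g$ is the gain of $\Sigma$, we call $\theta_*=\theta_*(g)$ the \emph{critical exponent} of
$\Sigma$.
\end{defn}

The function $L_\theta$ is nonincreasing and $L_\theta(\eps)\le C\eps^{\theta-1}$, so the
integral diverges for $\theta=1$. The gain of a direct sum is the supremum of the gains of its
components. Thus $\Sigma^N$ and $\Sigma$ have the same critical exponent.

\begin{remark}
The definition has the following meaning. A drift of wavelength $r$ and amplitude $r^\theta$ turns
a discrepancy $v$ between two solutions into a new impulse. Over a time $\tau$, and after
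averaging by the noise, this impulse has size at most of order $\tau r^\theta|v|_{\tau,r}$.
Impulses from successive intervals add up in the mean square sense. So $r^\theta g(r,t)$ is the
factor by which an impulse is reproduced after a delay of order $t$, and $L_\theta(\eps)$ is the
best growth rate offered by the wavelengths above $\eps$. If $A=0$, $\Gt=\Id$ and there is no
noise, then $g=t/r$, and the test reduces to Osgood's condition
$\int_0^1\eps^{-\theta}d\eps=\infty$.
\end{remark}

The two halves of the result use different assumptions.

\begin{hyp}\label{h2}
For every $t\in(0,1]$ we have $S(t)\Gt(E)\subseteq Q_t^{1/2}(H)$, and the function
$\chi(t):=\|Q_t^{-1/2}S(t)\Gt\|$ is integrable on $(0,1)$.
\end{hyp}

\begin{hyp}\label{h3}
Either the semigroup is analytic, or $E=H$ and $\Gt=\Id$.
\end{hyp}

Every system considered in \cite{AB} satisfies both. Our main result is the following.

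\begin{thm}\label{thm:main}
Let $\Sigma$ satisfy Hypotheses \ref{h2} and \ref{h3}, and let $\theta_*$ be its critical
exponent. Let $\theta\in(0,1)$ and $N\ge2$, and consider \eqref{SDE} for $\Sigma^N$ with an
arbitrary initial datum.
\begin{enumerate}[\rm(i)]
\item If $\theta>\theta_*$, then for every $b\in\Ct$ there is a strong solution and pathwise
uniqueness holds.
\item If $\theta<\theta_*$, then there is $b\in\Ct$ for which a weak solution exists and is unique
in law, pathwise uniqueness fails, and no solution is strong.
\end{enumerate}
\end{thm}

It follows at once from the next two statements.

\begin{thm}\label{thm:uniq}
Assume Hypotheses \ref{h2} and let $\theta\in(\theta_*,1)$. For every $b\in\Ct$ and $x\in H$,
equation \eqref{SDE} has a strong solution and pathwise uniqueness holds.
\end{thm}

\begin{thm}\label{thm:non}
Let $\Sigma=\Sigma_1\oplus\Sigma_2\oplus\Sigma_3$, where $\Sigma_1,\Sigma_2$ satisfy Hypotheses
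\ref{h3} and have gains $g_1,g_2$, and $\Sigma_3$ is arbitrary, possibly trivial. Let
$0<\theta<\theta_*(g_1\wedge g_2)$ and $x\in H$. There are $b\in\Ct$ and two weak solutions $X,Y$
to \eqref{SDE}, with the same filtration and the same noise, such that almost surely
$X\not\equiv Y$ on $[0,T]$ for every $T>0$. If $\Sigma$ satisfies Hypotheses \ref{h2}, then
uniqueness in law holds for this drift and no solution is strong.
\end{thm}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{A stability estimate}

Fix $b\in\Ct$ and $x\in H$. For $\kappa>0$, we call $X$ a \emph{$\kappa$-solution} if
\begin{equation}\label{beta}
X(t)=Z(t)+\int_0^tS(t-s)\Gt\beta_X(s)\,ds,
\end{equation}
where $\beta_X$ is progressively measurable and $\|\beta_X(s)-b(s,X(s))\|\le\kappa$. For a
nonincreasing function $\lambda:(0,1]\to[1,\infty)$ we set
\[
\mathcal A(\tau,r)^2=\sup_{\|h\|\le1}\int_\tau^1e^{-2\lambda(r)s}|S(s)\Gt h|^2_{\tau,r}\,ds,
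\qquad
J(\lambda)=\sum_{r\in\D}r^\theta\int_0^1\mathcal A(\tau,r)\frac{d\tau}{\sqrt\tau}.
\]

\begin{proposition}\label{prop:stab}
Assume Hypotheses \ref{h2}, and suppose that for some such $\lambda$
\begin{equation}\label{cond}
\int_0^1\frac{dr}{r\lambda(r)}=\infty,\qquad J(\lambda)<\infty .
\end{equation}
Then $\sup_t\E\|X(t)-Y(t)\|^2\to0$ as $\kappa\to0$, uniformly over all pairs $X,Y$ of
$\kappa$-solutions with the same filtration and noise. Moreover, \eqref{SDE} has a strong
solution and pathwise uniqueness holds.
\end{proposition}

\begin{proof}
The constants $C$ below do not depend on $\lambda$, $\kappa$, $X$ or $Y$. By \eqref{normbd},
$\mathcal A(\tau,r)\le Cr^{-1}\lambda(r)^{-1/2}$. Hence $J(n\lambda)\to0$ as $n\to\infty$ by
dominated convergence, and we may assume that $J(\lambda)$ is as small as we wish.

{\bf Step 1: the weight.} Define $\eps(t)$, $t\in[0,1]$, by
\[
\eps(0)=\kappa^{1/\theta},\qquad\theta\int_{\eps(0)}^{\eps(t)}\frac{dr}{r\lambda(r)}=t .
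\]
By \eqref{cond}, this defines an increasing function with values in $(0,1]$ when $\kappa$ is
small, and $\eps(1)\to0$ as $\kappa\to0$. Let $\phi(t)=\eps(t)^{-\theta}$. Since $\lambda$ is
nonincreasing,
\begin{equation}\label{weight}
\phi(t)\le e^{-\lambda(r)(t-s)}\phi(s)\qquad\text{if }s\le t\text{ and }\eps(t)\le r .
\end{equation}
For a process $\xi$ we write $\|\xi\|_\phi^2=\int_0^1\phi(t)^2\,\E\|\xi(t)\|^2dt$. We take
$\xi=\beta_X-\beta_Y$ and $\delta=X-Y$, with $\delta(t)=0$ for $t\le0$, and we set
\[
a(\tau)=\big\|\,t\mapsto\E_{t-\tau}\xi(t)\,\big\|_\phi,\qquad
\mathcal M=\int_0^1a(\tau)\frac{d\tau}{\sqrt\tau}.
\]
The function $a$ is bounded and nonincreasing, so $\mathcal M<\infty$. We shall bound
$\mathcal M$ independently of $\kappa$.

{\bf Step 2: from $\xi$ to $\delta$.} Let $\xi_0(t)=\E_0\xi(t)$ and
$\xi_m(t)=\E_{t-2^{-m}}\xi(t)-\E_{t-2^{1-m}}\xi(t)$ for $m\ge1$. By Lebesgue differentiation from
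the left, $\xi(t)$ is $\F_{t-}$-measurable for almost every $t$. Hence $\xi=\sum_m\xi_m$ in
$L^2(dt\otimes\Pp)$. Moreover $\|\xi_m\|_\phi\le a(2^{-m})$, which gives
\begin{equation}\label{summ}
\sum_{m\ge0}2^{-m/2}\|\xi_m\|_\phi\le2\mathcal M .
\end{equation}
If $s'>s+2^{-m}$, then $\xi_m(s)$ is $\F_{s'-2^{1-m}}$-measurable, while $\xi_m(s')$ has zero
conditional mean given this $\sigma$-field. Expanding the square, we get
\begin{equation}\label{orth}
\E\Big\|\int_0^1F(s)\xi_m(s)\,ds\Big\|^2\le2^{1-m}\int_0^1\E\|F(s)\xi_m(s)\|^2ds
\end{equation}
for every bounded, strongly measurable, deterministic $F:[0,1]\to\mathcal L(E;H)$. Define
\[
n_{\tau,r}(t)=\mathbf 1_{\{\eps(t)\le r\}}\big(\E|S(\tau)\delta(t-\tau)|_{\tau,r}^2\big)^{1/2},
\]
and note that $S(\tau)\delta(t-\tau)=\int_0^{(t-\tau)^+}S(t-s)\Gt\xi(s)\,ds$. By \eqref{orth},
\eqref{weight} and Fubini's theorem,
\begin{align*}
&\int_\tau^1\mathbf 1_{\{\eps(t)\le r\}}\phi(t)^2\,
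\E\Big|\int_0^{t-\tau}S(t-s)\Gt\xi_m(s)\,ds\Big|_{\tau,r}^2dt\\
&\qquad\le2^{1-m}\int_0^1\phi(s)^2\,\E\int_\tau^1e^{-2\lambda(r)u}|S(u)\Gt\xi_m(s)|_{\tau,r}^2\,du\,ds
\le2^{1-m}\mathcal A(\tau,r)^2\|\xi_m\|_\phi^2 .
\end{align*}
We take square roots and sum over $m$ by means of \eqref{summ}. This yields the first of the
bounds
\begin{equation}\label{nbd}
\|n_{\tau,r}\|_\phi\le3\mathcal A(\tau,r)\mathcal M,\qquad
\sup_t\ \phi(t)\big(\E\|\delta(t)\|^2\big)^{1/2}\le C\mathcal M .
\end{equation}
The second follows from \eqref{orth} with $F(s)=\mathbf 1_{\{s\le t\}}S(t-s)\Gt$, from
\eqref{summ} and from the monotonicity of $\phi$.

{\bf Step 3: from $\delta$ to $\xi$.} Set
$d(\tau,t)=\eps(t)^\theta+\sum_{r\in\D}r^\theta n_{\tau,r}(t)$. For $0\le s<t\le1$ and
$f:H\to E$, let
\[
\Delta(s,t;f)=\big\|\E_s[f(X(t))-f(Y(t))]\big\|_{L^2(\Omega;E)} .
\]
Apply Lemma \ref{lem:duh} to $X$ and to $Y$, and subtract. The difference of the first terms is
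estimated by Lemma \ref{lem:gauss} with $\eps=\eps(t)$. Replacing $\beta_X,\beta_Y$ with
$b(\cdot,X),b(\cdot,Y)$ costs at most $2\kappa\|\chi\|_{L^1}\|f\|_\theta$, and
$\kappa\le\eps(t)^\theta$. Therefore
\[
\Delta(s,t;f)\le C\|f\|_\theta\,d(t-s,t)+\int_s^t\Delta(s,u;f_u)\,du,\qquad
f_u(y):=D_{t-u}f(y)\,b(u,y).
\]
By \eqref{Dbd}, $\|f_u\|_\theta\le C_1\chi(t-u)\|f\|_\theta$. We iterate this inequality, starting
from $\Delta\le2\|f\|_\theta$. By \eqref{volterra} the remainder tends to zero and
$\rho=\sum_{n\ge1}(C_1\chi)^{*n}$ belongs to $L^1(0,1)$. We obtain
\[
\Delta(s,t;f)\le C\|f\|_\theta\Big(d(t-s,t)+\int_s^t\rho(t-u)\,d(u-s,u)\,du\Big).
\]
Choose $f=b(t,\cdot)$ and $s=(t-\tau)^+$. If $s=0$, the right-hand side is at most
$C\eps(t)^\theta$, because $\delta(0)=0$. In all cases,
\[
\|\E_{t-\tau}\xi(t)\|_{L^2(\Omega;E)}\le C\,d(\tau,t)+C\int_0^{\tau\wedge t}\rho(v)\,d(\tau-v,t-v)\,dv .
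\]
Let $\bar d(\tau)=\|d(\tau,\cdot)\|_\phi$. Since $\phi(t)\le\phi(t-v)$, Minkowski's inequality
and \eqref{nbd} give
\[
a\le C(\bar d+\rho*\bar d),\qquad
\bar d(\tau)\le1+3\mathcal M\sum_{r\in\D}r^\theta\mathcal A(\tau,r).
\]
Using $\tau^{-1/2}\le(\tau-v)^{-1/2}$ in the convolution, we conclude that
\[
\mathcal M\le C(1+\|\rho\|_{L^1})\int_0^1\bar d(\tau)\frac{d\tau}{\sqrt\tau}
\le C+CJ(\lambda)\mathcal M .
\]
As $J(\lambda)$ is small, $\mathcal M\le C$. By \eqref{nbd},
$\sup_t\E\|\delta(t)\|^2\le C\eps(1)^{2\theta}$, which tends to zero with $\kappa$.

{\bf Step 4: conclusion.} A weak solution is a $\kappa$-solution for every $\kappa$, so pathwise
uniqueness holds. For existence, define $\widehat X_n$ successively on intervals of length $1/n$
by
\[
\widehat X_n(t)=Z(t)+\int_0^{(t-1/n)^+}S(t-s)\Gt b(s,\widehat X_n(s))\,ds,
\]
and let $X_n(t)$ be the same expression with the integral extended up to $t$. Both processes are
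adapted to the filtration of $W$, and $\|X_n-\widehat X_n\|\le C/n$. Hence $X_n$ is a
$Cn^{-\theta}$-solution, and $(X_n)$ is a Cauchy sequence in $L^2(dt\otimes\Pp)$. The drifts
$b(\cdot,\widehat X_n)$ then converge in the same space, so $X_n-Z$ converges in
$L^2(\Omega;C([0,1];H))$. The limit of $X_n$ is a strong solution.
\end{proof}

\subsection{Proof of Theorem \ref{thm:uniq}}

Choose $\theta_0<\theta$ for which the integral in Definition \ref{def:theta} diverges, and let
$\lambda=L_{\theta_0}$. Then $g(r,t)\le r^{-\theta_0}e^{\lambda(r)t}$. Covering $[\tau,1]$ with
the intervals $[t,2t]$, where $t=2^j\tau\le1$ and $j\ge0$, we get
\[
\tau\mathcal A(\tau,r)^2\le\sum_te^{-2\lambda(r)t}g(r,t)^2
\le r^{-2\theta_0}\big(1+\log_2(1/\tau)\big).
\]
We use this bound for $\tau\ge r^2$, and $\mathcal A\le C/r$ for $\tau<r^2$. It follows that
\[
J(\lambda)\le C\sum_{r\in\D}r^{\theta-\theta_0}\big(1+\log(1/r)\big)^{3/2}<\infty,
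\]
and Proposition \ref{prop:stab} applies. \qed

\begin{remark}
Proposition \ref{prop:stab} with $\lambda\equiv1$ contains the uniqueness theorem of \cite{AB}.
Indeed, $\mathcal A(\tau,r)\le C\min\{\|\Gamma_\tau\|,1/r\}$, so that
$J(1)\le C\int_0^1\|\Gamma_\tau\|^{1-\theta}\tau^{-1/2}d\tau$. This is finite under
\eqref{ABcond}, because $\|\Gamma_\tau\Gt\|\ge\|S(\tau)\Gt\|\,\|Q_\tau\|^{-1/2}\ge c\tau^{-1/2}$
for small $\tau$ when $\Gt\ne0$. The proof also works for a common $\F_0$-measurable initial
datum, so longer time intervals are covered by concatenation.
\end{remark}

\subsection{Amplifiers}

The next lemma converts a large gain into the building block of the counterexample. An input in
the directions $h(s)$, applied during $[0,w]$, can be read during $[\sigma,\sigma+w]$ through
functionals $\ell_j$. Each of them is almost insensitive to the noise over a time $\tau$.

\begin{lemma}\label{lem:amp}
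Assume Hypotheses \ref{h3} and let $\eta\in(0,1)$. For every sufficiently small $c_0>0$ there is
$c>0$ with the following property. Let $r,t\in(0,1]$ satisfy $g(r,t)\ge1$, and let
$w=c_0r^\eta t$. Then there are $\sigma\in[w,2t]$, an integer $n$ with $\tau:=w/n\ge cr^3$, a
continuous function $h:[0,w]\to E$ with $\|h\|\le1$, vectors $\ell_1,\dots,\ell_n\in H$ and
numbers $a_1,\dots,a_n\ge0$ such that
\begin{enumerate}[\rm(a)]
\item $\|\ell_j\|\le1/r$ and $q_\tau(\ell_j)\le r^\eta$;
\item $\scal{S(\sigma+j\tau-s)\Gt h(s)}{\ell_j}\ge a_j$ for every $s\in[0,w]$;
\item $\tau^2\sum_ja_j^2\ge c\,r^{4\eta}g(r,t)^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $c_0\le1/2$ and write $g=g(r,t)$. Choose $\tau_0\le t$ and a unit vector $h_0$ such that the
continuous function $a(s)=|S(s)\Gt h_0|_{\tau_0,r}$ satisfies
$\tau_0\int_t^{2t}a(s)^2ds\ge g^2/2$. Since $a\le C/r$, we have $\tau_0\ge cr^2$. Let
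$n=\lceil2w/\tau_0\rceil$. Then $n\le3t/\tau_0$, and so
\begin{equation}\label{tau}
c_0r^\eta\tau_0/3\le\tau\le\tau_0/2 .
\end{equation}
In particular $\tau\ge cr^3$. By \eqref{norm}, for each $s$ there is $\ell(s)$ with
$\|\ell(s)\|\le1/r$, $q_{\tau_0}(\ell(s))\le1$ and $\scal{S(s)\Gt h_0}{\ell(s)}=a(s)$.

\emph{The analytic case.} Let $a_*=a(s_*)$ be the maximum of $a$ on $[t,2t]$, so that
$a_*^2\ge g^2/(2\tau_0t)\ge1/2$. The function $f(s)=\scal{S(s)\Gt h_0}{\ell(s_*)}$ satisfies
$|f|\le a_*=f(s_*)$ on $[t,2t]$. By analyticity, on the same interval,
$|f^{(m)}|\le C_mt^{-m}/r\le2C_mt^{-m}a_*/r$. For $m\ge1/\eta$, the Landau--Kolmogorov inequality
on $[t,2t]$ gives
\[
\|f'\|_\infty\le C\big(t^{-1}\|f\|_\infty+\|f\|_\infty^{1-1/m}\|f^{(m)}\|_\infty^{1/m}\big)
\le Cr^{-\eta}a_*/t .
\]
If $c_0$ is small, then $f\ge a_*/2$ on an interval $[\sigma-w,\sigma+w]\subseteq[t,2t]$ which
contains $s_*$. Take $h\equiv h_0$, $\ell_j=r^\eta\ell(s_*)$ and $a_j=r^\eta a_*/2$. Then (a) and
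(b) hold. Since $\tau^2\sum_ja_j^2=\tau wr^{2\eta}a_*^2/4$, property (c) follows from
\eqref{tau}.

\emph{The case $\Gt=\Id$.} Some interval of length $w$ in $[t,2t]$ carries at least a fraction
$w/(2t)$ of $\int_t^{2t}a^2$. Write it as $[\sigma+\tau,\sigma+\tau+w]$; then
$\sigma\ge t-w\ge w$. Let $s_j$ be a maximum point of $a$ on
$[\sigma+j\tau,\sigma+(j+1)\tau]$, and set
\[
h(s)=M^{-1}S(s)h_0,\qquad\ell_j=M^{-1}r^\eta S(s_j-\sigma-j\tau)^*\ell(s_j),\qquad
a_j=M^{-2}r^\eta a(s_j).
\]
For $u\le\tau$ we have $q_\tau(S(u)^*\ell)\le q_{2\tau}(\ell)\le q_{\tau_0}(\ell)$, which gives
(a). Property (b) holds with equality. Finally,
$\tau\sum_ja(s_j)^2\ge\frac w{2t}\int_t^{2t}a^2$, and (c) follows from \eqref{tau}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:non}}

The drift will read the first subsystem and push the second, then read the second and push the
first, and so on. Let $g=g_1\wedge g_2$, fix $\theta_1\in(\theta,\theta_*(g))$ and set
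$\eta=(\theta_1-\theta)/3$.

{\bf Step 1: the scales.} Let $\eps_k=\exp(-2^k)$, $\lambda_k=L_{\theta_1}(\eps_k)$ and
$D_k=2^k/\lambda_k$. By monotonicity,
\[
\sum_{k\ge1}D_k\le2\sum_{k\ge1}\int_{\eps_k}^{\eps_{k-1}}\frac{d\eps}{\eps L_{\theta_1}(\eps)}<\infty .
\]
From now on $k\ge k_0$, where $k_0$ is large. Then $\lambda_k>1$, and we can choose
$r_k\in[\eps_k,1]$ and $t_k\in(0,1]$ with
\begin{equation}\label{choice}
e^{\lambda_kt_k/2}\le r_k^{\theta_1}g(r_k,t_k)\le Ct_kr_k^{\theta_1-1}.
\end{equation}
Taking logarithms, we find $t_k\le CD_k$. We also have $r_k^{1-\theta_1}\le Ct_k$, so $r_k\to0$.
Set $N_k=1+\lceil40D_k/t_k\rceil$. Then
\begin{equation}\label{Nk}
N_kt_k\le CD_k,\qquad e^{-(N_k-1)\lambda_kt_k/4}\le\eps_k^{10}.
\end{equation}

{\bf Step 2: the drift.} \emph{Stage} $k$ consists of $N_k$ consecutive \emph{cycles}, and stage
$k+1$ comes before stage $k$. We number the cycles in chronological order by the integers
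$p\le0$. Let $i(p)\in\{1,2\}$ have the parity of $p$. If $p$ belongs to stage $k$, we put
$\varrho_p=r_k$ and apply Lemma \ref{lem:amp} to $\Sigma_{i(p)}$ at $(r_k,t_k)$, always with the
same $c_0$. This gives $w_p,\sigma_p,n_p,\tau_p,h_p,\ell_{p,j},a_{p,j}$. The length $w_p$ is
constant within a stage.

Cycle $p$ starts at a time $T_p$, and we write $s_{p,j}=T_p+\sigma_p+j\tau_p$. For $p<0$ we
define an index set $J_p$, intervals $I_{p,j}=[s_{p,j}-\tau_p',s_{p,j})$ for $j\in J_p$, and the
next starting time, as follows.
\begin{itemize}
\item If $p$ is not the last cycle of its stage, then $J_p=\{1,\dots,n_p\}$, $\tau'_p=\tau_p$ and
$T_{p+1}=T_p+\sigma_p$.
\item If $p$ is the last cycle of its stage, then $J_p$ consists of one index $j$ which maximizes
$a_{p,j}$, while $\tau_p'=\tau_p\wedge w_{p+1}$ and $T_{p+1}=s_{p,j}-\tau'_p$.
\end{itemize}
In stage $k$ we have $w_p\le T_{p+1}-T_p\le3t_k$. By \eqref{Nk} these increments are summable, so
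the times are determined by requiring that $T_p\to0$ as $p\to-\infty$. For large $k_0$ we have
$T_0+w_0\le T_1:=1$. In both cases,
\[
I_{p,j}\subseteq[T_{p+1},T_{p+1}+w_{p+1})\subseteq[T_{p+1},T_{p+2}),\qquad j\in J_p,
\]
and all the intervals $I_{p,j}$ are disjoint.

Let $\zeta_{p,j}$ be uniformly distributed on the square $[-1,1]^2\subset\mathbb C$, and let
$\zeta_*$ be uniformly distributed on $[-1,1]$. These variables are independent of each other and
of $W$, and $\zeta$ denotes the whole family. For $p<0$, $j\in J_p$ and $s\in I_{p,j}$ we set
\begin{equation}\label{drift}
b(s,y)=\varrho_p^\theta\,
\operatorname{Re}\Big[\zeta_{p,j}\exp\big(\mathrm i\scal{S(s_{p,j}-s)y}{\ell_{p,j}}\big)\Big]\,
h_{p+1}(s-T_{p+1}),
\end{equation}
and we set $b=0$ at all other times. The function in \eqref{drift} is bounded by
$2\varrho_p^\theta$ and has Lipschitz constant at most $2M\varrho_p^{\theta-1}$. Hence $b\in\Ct$
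for every value of $\zeta$. On $[T_{p+1},T_{p+2})$ the drift depends only on the component $i(p)$
and acts only on the component $i(p+1)$.

{\bf Step 3: two approximate solutions.} Let $K>k_0$ and let $p_K$ be the first cycle of stage
$K$. We define $X^K$ and $Y^K$ by \eqref{beta}. Before time $T_{p_K+1}$ we take
\[
\beta_{X^K}=0,\qquad
\beta_{Y^K}(s)=\zeta_*r_K^\theta\,h_{p_K}(s-T_{p_K})\,\mathbf 1_{[0,w_{p_K})}(s-T_{p_K}).
\]
From that time on we take $\beta_{X^K}=b(\cdot,X^K)$ and $\beta_{Y^K}=b(\cdot,Y^K)$. Since $b$ is
Lipschitz continuous in space away from time zero, both processes are defined path by path and
are adapted. Let $\delta=\delta^K=Y^K-X^K$.

Let $p_K\le p<0$ and $j\in J_p$. The drift does not act on the component $i(p)$ during
$[T_{p+1},T_{p+2})$. Therefore
\[
d_{p,j}:=\scal{S(s_{p,j}-s)\delta(s)}{\ell_{p,j}}
\]
does not depend on $s\in[T_{p+1},s_{p,j}]$. For the same reason, almost surely and for almost
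every $s\in I_{p,j}$, the phase $\psi_{p,j}(s):=\scal{S(s_{p,j}-s)X^K(s)}{\ell_{p,j}}$ is the sum
of a term independent of $s$ and of
\[
\int_{s_{p,j}-\tau'_p}^s\scal{G^*S(s_{p,j}-u)^*\ell_{p,j}}{dW(u)} .
\]
This martingale depends only on $W$. By Lemma \ref{lem:amp}(a), its quadratic variation on
$I_{p,j}$ is at most $\varrho_p^{2\eta}$. It thus leaves $[-1,1]$ with probability at most
$2\exp(-\varrho_p^{-2\eta}/2)\le C\varrho_p^3$. Let $\Omega_k$ be the event that none of the
martingales of the stages $l\ge k$ leaves $[-1,1]$. Stage $l$ contains at most $CN_lt_lr_l^{-3}$
intervals, so \eqref{Nk} gives
\begin{equation}\label{good}
\Pp(\Omega_k^c)\le C\sum_{l\ge k}D_l .
\end{equation}

{\bf Step 4: amplification.} Fix $k$ with $k_0<k\le K$ and a noise path in $\Omega_k$. In this
step expectations are taken with respect to $\zeta$, and we consider the stages $K,\dots,k$. The
output of cycle $p$ is measured by
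\[
m_p=\alpha_p\Big(\sum_{j\in J_p}|e^{\mathrm id_{p,j}}-1|^2\Big)^{1/2},\qquad\text{where }
\alpha_p=\varrho_p^\theta\tau'_p .
\]
We also set $\Theta_p=\alpha_p(\sum_{j\in J_p}a_{p,j}^2)^{1/2}$. Let $\mathcal H_p$ be generated
by $\zeta_*$ and by the $\zeta_{p',j}$ with $p'<p$. Then $\delta(T_{p+1})$, $d_{p,j}$,
$\psi_{p,j}$ and $m_p$ are $\mathcal H_p$-measurable. By \eqref{drift}, for $l\in J_{p+1}$,
\[
d_{p+1,l}=\scal{S(s_{p+1,l}-T_{p+1})\delta(T_{p+1})}{\ell_{p+1,l}}
+\sum_{j\in J_p}\operatorname{Re}(\zeta_{p,j}z_{j,l}),
\]
with the $\mathcal H_p$-measurable coefficients
\[
z_{j,l}=\varrho_p^\theta(e^{\mathrm id_{p,j}}-1)\int_{I_{p,j}}e^{\mathrm i\psi_{p,j}(s)}
\scal{S(s_{p+1,l}-s)\Gt h_{p+1}(s-T_{p+1})}{\ell_{p+1,l}}\,ds .
\]
By Lemma \ref{lem:amp}(b), the last scalar product is at least $a_{p+1,l}$. The phase stays
within distance $1$ of a constant, and $\cos1>1/2$. Hence
$\sum_j|z_{j,l}|^2\ge m_p^2a_{p+1,l}^2/4$. We apply Lemma \ref{lem:anti} conditionally on
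$\mathcal H_p$, and find that $u_p:=\E\,m_p^{-1/2}$ satisfies
\begin{equation}\label{rec}
u_{p+1}\le C\Theta_{p+1}^{-1/2}u_p+C\alpha_{p+1}^{-1/2}.
\end{equation}
This also holds for $p=p_K-1$ if we define $m_{p_K-1}=r_K^\theta w_{p_K}$. Indeed, $d_{p_K,l}$ is
the product of $\zeta_*$ and a deterministic number which is at least $m_{p_K-1}a_{p_K,l}$.

Let $p$ belong to stage $l$. Since $r_l,r_{l-1}\ge\eps_l$, we have $\alpha_p\ge c\eps_l^4$. By
Lemma \ref{lem:amp}(c) and \eqref{choice},
\begin{equation}\label{Theta}
r_l^\theta\tau_p\Big(\sum_{j=1}^{n_p}a_{p,j}^2\Big)^{1/2}
\ge c\,r_l^{\theta+2\eta}g(r_l,t_l)\ge c\,r_l^{-\eta}e^{\lambda_lt_l/2}.
\end{equation}
Recall that $r_l\to0$ and $k_0$ is large. If $p$ is not the last cycle of its stage, the
left-hand side of \eqref{Theta} is $\Theta_p$, so the factor $C\Theta_p^{-1/2}$ in \eqref{rec} is
at most $\frac12e^{-\lambda_lt_l/4}$. If $p$ is the last cycle, then \eqref{Theta} and
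$n_p\tau_p^2\le1$ give $\max_ja_{p,j}\ge1$, so $\Theta_p\ge c\eps_l^4$.

Let $v_l$ be the value of $u_p$ at the last cycle of stage $l$, with $v_{K+1}=u_{p_K-1}$.
Iterating \eqref{rec} through stage $l$ and using \eqref{Nk}, we get
\[
v_l\le C\eps_l^{-2}\big(\eps_l^{10}v_{l+1}+\eps_l^{-2}\big),\qquad v_{K+1}\le C\eps_K^{-2}.
\]
Since $\eps_{l+1}=\eps_l^2$, downward induction gives $v_l\le\eps_l^{-5}$ for $k\le l\le K+1$,
provided that $k_0$ is large.

Let $p$ be the last cycle of stage $k$, let $J_p=\{j\}$ and put $\bar T_k=T_{p+1}$. By Markov's
inequality, $m_p<\eps_k^{12}$ has probability at most $\eps_k$. On the other hand,
$m_p\le|d_{p,j}|\le M\|\delta(\bar T_k)\|/\eps_k$. We now integrate with respect to the noise and
use \eqref{good}. For all $K\ge k>k_0$ we obtain
\begin{equation}\label{sep}
(\Pp_\zeta\otimes\Pp)\big(\|\delta^K(\bar T_k)\|<\eps_k^{13}/M\big)
\le\pi_k:=\eps_k+C\sum_{l\ge k}D_l .
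\end{equation}

{\bf Step 5: the limit.} Since $\pi_k\to0$, there is an infinite set $\mathcal N$ of integers
$k>k_0$ with $\sum_{k\in\mathcal N}\pi_k<\infty$. By \eqref{sep} and Fatou's lemma, we can fix a
value of $\zeta$ and a sequence $K\to\infty$ along which
\begin{equation}\label{fatou}
\sup_K\sum_{k\in\mathcal N,\ k\le K}\Pp\big(\|\delta^K(\bar T_k)\|<\eps_k^{13}/M\big)<\infty .
\end{equation}
The drift $b$ is now deterministic.

The functions $h_p$ are continuous and $r_k\to0$. Hence all the values of $\beta_{X^K}$ and
$\beta_{Y^K}$ lie in one compact subset of $E$. By the Arzel\`a--Ascoli theorem, the paths of
$X^K-Z$ and $Y^K-Z$ lie in one compact subset of $C([0,1];H)$. Identify $W$ with the sequence of
its coordinates. Along a further subsequence, $(X^K-Z,Y^K-Z,W,Z)$ converges in law in
\[
C([0,1];H)^2\times C([0,1];\R^\N)\times L^2(0,1;H)
\]
to a limit $(V,V',W,Z)$. The law of $(W,Z)$ is unchanged, so $Z$ is still the
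Ornstein--Uhlenbeck process driven by $W$. The independence of the increments of $W$ after time
$t$ from the first three components up to time $t$ passes to the limit. Thus $W$ is a Wiener
process for the augmented filtration of $(V,V',W)$. The quantity
\[
\sup_t\Big\|V(t)-\int_0^tS(t-s)\Gt b(s,Z(s)+V(s))\,ds\Big\|
\]
is a continuous function of $(V,Z)$, and for the approximations it is at most $CT_{p_K+1}\to0$.
Hence $X=Z+V$ and $Y=Z+V'$ are weak solutions.

By \eqref{fatou} and the portmanteau theorem,
\[
\sum_{k\in\mathcal N}\Pp\big(\|X(\bar T_k)-Y(\bar T_k)\|<\eps_k^{13}/M\big)<\infty .
\]
So, almost surely, $X(\bar T_k)\ne Y(\bar T_k)$ for all large $k\in\mathcal N$. As
$\bar T_k\to0$, this proves the first assertion. The second follows from Proposition
\ref{prop:law}. \qed

\section{Applications to specific models}\label{sec:appl}

In the examples the critical exponent is computed by the following rule.

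\begin{lemma}\label{lem:rule}
Let $\vartheta\in[0,1)$.
\begin{enumerate}[\rm(i)]
\item If $g(r,t)\le Cr^{-\vartheta}$ for all $r,t$, then $\theta_*(g)\le\vartheta$.
\item If there are $c,m,\kappa,t_0>0$ such that $g(r,t)\ge ct^mr^{-\vartheta}$ whenever
$r^\kappa\le t\le t_0$, then $\theta_*(g)\ge\vartheta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For $\theta>\vartheta$ we have $r^\theta g\le1$ for small $r$, so $L_\theta$ is bounded.

(ii) For $\theta<\vartheta$, take $t=r^\eta$ with $0<\eta\le\kappa$ and $m\eta<\vartheta-\theta$.
Then $L_\theta(r)\ge r^{-\eta}$ for small $r$, and the integral converges.
\end{proof}

\subsection{Stochastic damped wave and Euler--Bernoulli beam equations}

Let $\Lambda$ be a self-adjoint operator on an infinite-dimensional space $U$, with an
orthonormal basis of eigenvectors and eigenvalues $0<\mu_1\le\mu_2\le\dots$. For $\rho>0$,
$\alpha\in(0,1)$ and $\gamma\ge0$ we consider
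\begin{equation}\label{damped}
y''(t)=-\Lambda y(t)-\rho\Lambda^\alpha y'(t)+F(t,y(t),y'(t))+\Lambda^{-\gamma}\dot W(t).
\end{equation}
As in \cite{AB}, this is \eqref{SDE} for $X=(\Lambda^{1/2}y,y')$, with $H=U\times U$, $E=U$ and
\[
A=\begin{pmatrix}0&\Lambda^{1/2}\\-\Lambda^{1/2}&-\rho\Lambda^\alpha\end{pmatrix},\quad
\Gt=\begin{pmatrix}0\\ \Id\end{pmatrix},\quad G=\Gt\Lambda^{-\gamma},\quad
b(t,z)=F(t,\Lambda^{-1/2}z_1,z_2).
\]

\begin{thm}\label{thm:damped}
Assume that $2\gamma<\nu:=\min\{\alpha,1-\alpha\}$ and $\sum_n\mu_n^{-2\gamma-\alpha}<\infty$.
Then $\theta_*=2/3$, and for every initial datum in $H$ the following holds. If
$\theta\in(2/3,1)$, then \eqref{damped} has a pathwise unique strong solution for every
$F\in\Ct$. If $\theta\in(0,2/3)$, there is $F\in\Ct$ for which \eqref{damped} is well posed in
law, pathwise uniqueness fails and no solution is strong.
\end{thm}

\begin{proof}
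The system is a direct sum of planar systems, one for each eigenvalue $\mu$. We estimate them
with constants independent of $\mu$. Set
\[
\omega=\mu^{1/2},\qquad d=\rho\mu^\alpha,\qquad D=\omega\vee d,\qquad
\varkappa=d\omega^2/D^2=\min\{d,\omega^2/d\}.
\]
Then $c\mu^\nu\le\varkappa\le D$. Since $A+A^*=-2d\,\Gt\Gt^*$, the semigroup is contractive and
\begin{equation}\label{FD}
Q_\tau=\frac{\mu^{-2\gamma}}{2d}\big(\Id-S(\tau)S(\tau)^*\big),\qquad
\int_\tau^\infty\|S(s)\Gt\|^2ds\le\frac{\|S(\tau)\|^2}d .
\end{equation}
In particular, $\Tr Q_1<\infty$ for the full system.

Let $\tau\le1/D$ and $z\in\R^2$. Let $y$ be the cubic polynomial with $y(0)=y'(0)=0$ and
$(\omega y(\tau),y'(\tau))=z$. Then $|y^{(j)}|\le C\tau^{-j}\|z\|/\omega$ on $[0,\tau]$. The
control $\mu^\gamma(y''+dy'+\omega^2y)$ steers $0$ to $z$, and its $L^2$-norm is at most
$C\mu^\gamma\omega^{-1}\tau^{-3/2}\|z\|$. Hence
\begin{equation}\label{short}
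\|Q_\tau^{-1}\|\le C\mu^{2\gamma-1}\tau^{-3},\qquad\tau\le1/D .
\end{equation}
At $\tau=1/D$, \eqref{FD} and \eqref{short} give $\|S(1/D)\|^2\le1-c\varkappa/D$. Therefore
$\|S(\tau)\|\le e^{-c\varkappa\tau}$ for $\tau\ge1/D$, and $\|S(\tau)\|\le Ce^{-c\varkappa\tau}$
for all $\tau$. By \eqref{FD} again,
\begin{equation}\label{long}
\|Q_\tau^{-1}\|\le\frac{C\mu^{2\gamma}d}{1\wedge\varkappa\tau},\qquad\tau\ge1/D .
\end{equation}

By \eqref{normbd}, $|v|^2_{\tau,r}\le r^{-4/3}\|Q_\tau^{-1}\|^{1/3}\|v\|^2$. Combining this with
\eqref{FD}, \eqref{short} and \eqref{long}, we get
\[
r^{4/3}g(r,t)^2\le\frac Cd\,\sup_{\tau>0}\ \tau\|Q_\tau^{-1}\|^{1/3}e^{-c\varkappa\tau}
\le C\,\frac{\mu^{(2\gamma-1)/3}}d+C\,\frac{\mu^{2\gamma/3}}{d^{2/3}\varkappa}\le C .
\]
So $\theta_*\le2/3$ for the full system.

To check Hypotheses \ref{h2}, let $f(s)=\Gt^*S(s)^*\ell$. For $u\le t/2$, the Cayley--Hamilton
theorem gives
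\[
f(t)=\operatorname{tr}S(u)\,f(t-u)-\det S(u)\,f(t-2u).
\]
Averaging over $u\in[t/4,t/2]$, we find
$|f(t)|\le Ce^{-c\varkappa t}t^{-1/2}\mu^\gamma q_t(\ell)$. Taking the supremum over $\mu$ gives
$\chi(t)\le Ct^{-1/2-\gamma/\nu}$, which is integrable. Theorem \ref{thm:uniq} now covers
$\theta>2/3$.

Finally, fix $\mu$ and take $\ell=(1,0)$. For small $s$ we have $cs\le f(s)\le Cs$, so
$q_\tau(\ell)^2\le C\tau^3$. With $\tau=r^{2/3}$, formula \eqref{norm} yields
$g(r,t)\ge ct^{3/2}r^{-2/3}$ for $r^{2/3}\le t\le t_0$. Thus $\theta_*(g_1\wedge g_2)\ge2/3$ for
the first two planar systems, whose semigroups are analytic. We apply Theorem \ref{thm:non} to
these two. The drift \eqref{drift} involves only two modes, so it corresponds to some $F\in\Ct$.
\end{proof}

\begin{remark}
For the wave equation on an interval, $\mu_n\asymp n^2$, and admissible values of $\gamma$ exist
for every $\alpha\in(1/4,1)$. For the beam equation in dimension $m\le3$, $\mu_n\asymp n^{4/m}$,
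and they exist for every $\alpha\in(m/8,1)$. In \cite{AB} one needs $\alpha\ge1/2$, and the
exponent depends on the parameters. For instance, for $m=3$ and $\alpha=1/2$ that paper requires
$\theta>5/6$ and a summability condition on $F$. The value $2/3$ refers to the whole class $\Ct$.
The drifts \eqref{drift} depend on both $y$ and $y'$, and smaller classes may have a lower
threshold; compare \cite{kin} for kinetic equations.
\end{remark}

\subsection{Stochastic heat equation}

Here $E=U=H$, $\Gt=\Id$ and $A=-\Lambda$, with $\Lambda$ as above.

\begin{proposition}\label{prop:col}
Let $G=\Lambda^{-\gamma/2}$ with $0\le\gamma<1$ and $\sum_n\mu_n^{-1-\gamma}<\infty$. Then
$\theta_*=0$, and \eqref{SDE} has a pathwise unique strong solution for all $\theta\in(0,1)$,
$b\in\Ct$ and $x\in H$.
\end{proposition}

\begin{proof}
Since $Q_\tau=\frac12\Lambda^{-1-\gamma}(\Id-e^{-2\tau\Lambda})$, we have
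\[
\chi(t)^2=\sup_n\frac{2\mu_n^{1+\gamma}}{e^{2\mu_nt}-1}\le Ct^{-1-\gamma},\qquad
g(r,t)^2\le\sup_{n,\tau}\frac{\tau\mu_n^\gamma}{e^{2\mu_n\tau}-1}\le\mu_1^{\gamma-1}.
\]
Apply Lemma \ref{lem:rule}(i) and Theorem \ref{thm:uniq}.
\end{proof}

For the heat equation in dimension $3$ this allows every $\theta>0$, against $\theta>2/3$ in
\cite{AB} and $\theta>1/3$ in \cite{ABGS}. We now turn to a noise which does not commute with
$A$. On $H=L^2(\R/2\pi\mathbb Z)$, with $\Lambda=1-\partial_\xi^2$, consider
\begin{equation}\label{heat}
dX(t)=-\Lambda X(t)\,dt+b(t,X(t))\,dt+|\sin\xi|^p\,dW(t).
\end{equation}

\begin{thm}\label{thm:heat}
Let $0<p<1$. The critical exponent of \eqref{heat} is
\[
\theta_*=\frac{(2p-1)^+}{2p+2},
\]
and for every initial datum the following holds. If $\theta\in(\theta_*,1)$, there is a pathwise
unique strong solution for every $b\in\Ct$. If $\theta\in(0,\theta_*)$, there is $b\in\Ct$ for
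which \eqref{heat} is well posed in law, pathwise uniqueness fails and no solution is strong.
\end{thm}

\begin{proof}
The operators $S(s)$ are self-adjoint contractions with $\|S(s)v\|_\infty\le Cs^{-1/4}\|v\|$, and
$\Tr Q_1\le\Tr\Lambda^{-1}<\infty$. Let $\sigma=(1+p)/2<1$ and $\vartheta=(2p-1)/(2p+2)$.

{\bf Step 1.} The set $\{|\sin\xi|<a\}$ has measure at most $Ca$. Hence
$\|v\|\le a^{-p}\|Gv\|+C\sqrt a\,\|v\|_\infty$ for every $a>0$. We apply this to $v=S(s)\ell$,
with $a$ a small multiple of $\sqrt\tau$, and average over $s\in[3\tau/4,\tau]$. This gives
\[
\|S(\tau)\ell\|\le C\tau^{-\sigma}q_\tau(\ell)+\tfrac14\|S(\tau/2)\ell\| .
\]
We iterate, as in Miller's telescoping argument \cite{Mil}, and obtain
\begin{equation}\label{obs}
\|S(\tau)\ell\|\le C\tau^{-\sigma}q_\tau(\ell).
\end{equation}
Thus $\chi(t)\le Ct^{-\sigma}$ and Hypotheses \ref{h2} hold.

{\bf Step 2.} Let $p>1/2$. The same splitting and the Cauchy--Schwarz inequality give
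$\|v\|_{L^1}\le Ca^{1/2-p}\|Gv\|+C\sqrt a\,\|v\|$. Optimizing in $a$, we get
\[
\|v\|_{L^1}\le C\|Gv\|^{1/(2p)}\|v\|^{1-1/(2p)} .
\]
Let $q_\tau(\ell)\le1$ and $\|\ell\|\le1/r$. There is $u\in[\tau/4,\tau/2]$ such that
$v=S(u)\ell$ satisfies $\sqrt\tau\,\|Gv\|\le2$. By \eqref{obs},
\[
\sqrt\tau\,\|v\|\le C\sqrt\tau\min\{\tau^{-\sigma},r^{-1}\}\le Cr^{-p/(1+p)} .
\]
Therefore $\sqrt\tau\,\|v\|_{L^1}\le Cr^{-\vartheta}$. For $s\ge\tau$ and $\|h\|\le1$ it follows
that
\[
\sqrt\tau\,|\scal{S(s)h}\ell|\le\sqrt\tau\,\|S(s-u)h\|_\infty\|v\|_{L^1}
\le Cs^{-1/4}r^{-\vartheta}.
\]
By \eqref{norm}, $g\le Cr^{-\vartheta}$, and so $\theta_*\le\vartheta$. The operator $Q_\tau$
decreases with $p$, so $g$ increases with $p$. Letting $p\downarrow1/2$, we see that $\theta_*=0$
for $p\le1/2$.

{\bf Step 3.} Let again $p>1/2$. The system is the direct sum of its restrictions to the spaces
$H_\pm=\{v:v(\cdot+\pi)=\pm v\}$. Let $g_\pm$ be their gains, and let
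$\ell_\pm=S(\tau)(\delta_0\pm\delta_\pi)$ with $\tau=r^{1/\sigma}$. The Gaussian bound for the
heat kernel gives
\[
q_\tau(\ell_\pm)^2\le C\tau^{p+1/2},\qquad r^2\|\ell_\pm\|^2\le Cr^2\tau^{-1/2}=C\tau^{p+1/2}.
\]
For $h_+=1$ and $h_-=\cos\xi$ we have $\scal{S(s)h_\pm}{\ell_\pm}\ge c$ when $s\le2$. By
\eqref{norm},
\[
g_\pm(r,t)\ge c\sqrt t\,\tau^{1/4-p/2}=c\sqrt t\,r^{-\vartheta},\qquad r^{1/\sigma}\le t\le1 .
\]
Hence $\theta_*(g_+\wedge g_-)\ge\vartheta$. Theorems \ref{thm:uniq} and \ref{thm:non} conclude
the proof.
\end{proof}

\begin{remark}
The vectors $\ell_\pm$ show that \eqref{obs} is optimal, so $\|\Gamma_t\|\asymp t^{-(1+p)/2}$ for
\eqref{heat}. The same is true for $G=\Lambda^{-p/2}$, whose critical exponent is $0$ by
Proposition \ref{prop:col}. For $p\in(1/2,1)$ the two equations have the same generator and the
same order of control cost, but different thresholds.
\end{remark}

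\subsection{Counterexamples concerning the hypotheses}\label{sub:counter}

\emph{Hypotheses \ref{h2} cannot be removed from Theorem \ref{thm:uniq}.} On $\R^2$ consider
$dx=v\,dt$, $dv=dW$, with $\Gt=\Id$. Since $\|Q_\tau^{-1}\|\le C\tau^{-3}$, \eqref{normbd} gives
$g\le Cr^{-2/3}$, so $\theta_*\le2/3$. For any $\theta\in(0,1)$ take
\[
b(x,v)=\big((|x|\wedge1)^\theta-\max\{-1,\min\{v,1\}\},\ 0\big)
\]
and the initial datum $0$. Until $|W|$ reaches $1$, the first equation is
$x'=(|x|\wedge1)^\theta$. Its minimal and maximal solutions on $[0,1]$ are adapted and distinct.

\emph{Theorem \ref{thm:main}{\rm(ii)} can fail for $N=1$.} Let $H=\R\times\ell^2$, $U=\ell^2$,
$E=\R$ and $z=(2^{-k/4})_{k\ge1}$. Set
\[
A=\operatorname{diag}(0,-2,-4,-8,\dots),\qquad Gu=(\scal zu,u),\qquad\Gt h=(h,0).
\]
Given $t\le1$, choose $k$ with $2\le2^kt<4$. We can reach $(1,0)$ by a control in the $k$-th
coordinate which has integral $1/z_k$ and is orthogonal to $s\mapsto e^{-2^k(t-s)}$. By scaling,
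$\chi(t)\le Ct^{-1/2}/z_k\le Ct^{-3/4}$, so Hypotheses \ref{h2} and \ref{h3} hold. For
$\ell=(1,-z)$ we have
\[
q_\tau(\ell)^2\le\tau\sum_kz_k^2(1\wedge2^k\tau)^2\le C\tau^{3/2}.
\]
The choice $\tau=r^{4/3}\le t$ gives $g(r,t)\ge c\sqrt t\,r^{-1/3}$, so $\theta_*\ge1/3$.
However, two solutions with the same noise differ only in the first coordinate, by an absolutely
continuous function. Taking the maximum of their first coordinates gives another solution. By
Proposition \ref{prop:law} the three solutions have the same law, so they coincide. Thus pathwise
uniqueness holds for every $\theta>0$.

\appendix
\section{Auxiliary results}\label{app}

\subsection{The Ornstein--Uhlenbeck semigroup}

For a bounded Borel function $f$ on $H$, with values in a separable Hilbert space, let
$R_tf(y)=\E f(S(t)y+W_A(t))$. The Cameron--Martin formula \cite{DZ} gives
\begin{equation}\label{CM}
\frac d{da}\Big|_{a=0}\E f(z+av+W_A(t))=\E\big[f(z+W_A(t))\,N_{t,v}\big],\qquad
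v\in Q_t^{1/2}(H).
\end{equation}
Here $N_{t,v}$ is a centered Gaussian variable with standard deviation $\|Q_t^{-1/2}v\|$. It is
linear in $v$ and does not depend on $z$ or $f$. The next lemma is a multiscale form of an
interpolation argument in \cite{ABGS}.

\begin{lemma}\label{lem:gauss}
For $\theta\in(0,1)$, $\tau,\eps\in(0,1]$ and $y,y'\in H$,
\[
\|R_\tau f(y)-R_\tau f(y')\|\le C\|f\|_\theta
\Big(\eps^\theta+\sum_{r\in\D,\ r\ge\eps}r^\theta|S(\tau)(y-y')|_{\tau,r}\Big),
\]
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
By testing with unit vectors, we may assume that $f$ is real and $\|f\|_\theta\le1$. The function
$f_r(y)=\inf_z\{f(z)+r^{\theta-1}\|y-z\|\}$ has Lipschitz constant at most $r^{\theta-1}$, and
$0\le f-f_r\le r^\theta$. Let $\varphi_1=f_1$, and $\varphi_r=f_r-f_{2r}$ for $r\in\D$, $r<1$.
Then $|\varphi_r|\le2r^\theta$, the Lipschitz constant of $\varphi_r$ is at most $2r^{\theta-1}$,
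and $|f-\sum_{r\ge\eps}\varphi_r|\le2\eps^\theta$.

Write $v=S(\tau)(y-y')$ as $v_1+v_2$, with $v_1=Q_\tau(Q_\tau+r^2\Id)^{-1}v$. By the spectral
theorem, $\|Q_\tau^{-1/2}v_1\|\le|v|_{\tau,r}$ and $\|v_2\|\le r|v|_{\tau,r}$. We use \eqref{CM}
for the shift by $v_1$ and the Lipschitz bound for the shift by $v_2$. This gives
$|R_\tau\varphi_r(y)-R_\tau\varphi_r(y')|\le4r^\theta|v|_{\tau,r}$, and we sum over $r$.
\end{proof}

In the rest of this subsection we assume Hypotheses \ref{h2}. Let $D_tf(y)h$ be the derivative of
$R_tf$ at $y$ in the direction $\Gt h$. By \eqref{CM} it exists, is linear in $h\in E$, and
satisfies
\begin{equation}\label{Dbd}
\|D_tf(y)\|\le\chi(t)\|f\|_\infty,\qquad
\|D_tf(y)-D_tf(y')\|\le M\chi(t)\|f\|_\theta\|y-y'\|^\theta .
\end{equation}
It is jointly Borel, being a limit of difference quotients. For every $a>0$ we have
$\|\chi^{*n}\|_{L^1(0,1)}\le e^a(\int_0^1e^{-at}\chi(t)\,dt)^n$. Taking $a$ large, we see that
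\begin{equation}\label{volterra}
\sum_{n\ge1}C^n\|\chi^{*n}\|_{L^1(0,1)}<\infty\qquad\text{for every }C>0 .
\end{equation}

\begin{lemma}\label{lem:duh}
Let $X$ be given by \eqref{beta}, with $\beta_X$ bounded and progressively measurable. For every
bounded Borel $f$ and $0\le s<t\le1$,
\[
\E_sf(X(t))=R_{t-s}f(X(s))+\int_s^t\E_s\big[D_{t-u}f(X(u))\beta_X(u)\big]\,du .
\]
\end{lemma}

\begin{proof}
Let first $f=e^{\mathrm i\scal\cdot\ell}$. The process $m(u)=\scal{S(t-u)X(u)}\ell$ has a
continuous version, with
\[
dm(u)=\scal{S(t-u)\Gt\beta_X(u)}\ell\,du+\scal{G^*S(t-u)^*\ell}{dW(u)} .
\]
Since $R_{t-u}f(X(u))=\exp(\mathrm im(u)-q_{t-u}(\ell)^2/2)$, the identity follows from the
one-dimensional It\^o formula. For a general scalar $f$, multiply both sides by the indicator of
an event in $\F_s$ and take expectations. By \eqref{CM} and the integrability of $\chi$, each side
becomes the integral of $f$ against a finite signed measure on $H$. The two measures have the
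same Fourier transform, so they coincide. The vector-valued case follows by taking coordinates.
\end{proof}

The next statement is standard in this setting. Its second part is the dual Yamada--Watanabe
argument, see \cite{On}.

\begin{proposition}\label{prop:law}
Under Hypotheses \ref{h2}, uniqueness in law holds for every $b\in\Ct$. If there is a strong
solution, then pathwise uniqueness holds.
\end{proposition}

\begin{proof}
Iterate Lemma \ref{lem:duh} with $\beta_X=b(\cdot,X)$. By \eqref{Dbd} and \eqref{volterra}, we
get $\E_sf(X(t))=P_{s,t}f(X(s))$, where $P_{s,t}f$ is the sum of a uniformly convergent series
which does not depend on the solution. This determines the law of $X$. For $\ell\in D(A^*)$,
\[
\scal{G^*\ell}{W(t)}=\scal{X(t)-x}\ell
-\int_0^t\big(\scal{X(s)}{A^*\ell}+\scal{\Gt b(s,X(s))}\ell\big)\,ds,
\]
and $G^*(D(A^*))$ is dense in $U$ because $G$ is injective. So the law of $(X,W)$ is determined as
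well. If one solution satisfies $X(t)=\Phi_t(W)$ with Borel maps $\Phi_t$, then every solution
satisfies the same identity. This is pathwise uniqueness.
\end{proof}

\subsection{An anti-concentration estimate}

\begin{lemma}\label{lem:anti}
Let $U_1,\dots,U_n$ be independent and uniformly distributed on $[-1,1]$. Consider finitely many
variables $d_l=d_l^0+\sum_jc_{l,j}U_j$, with deterministic real coefficients. Suppose that
$(\sum_jc_{l,j}^2)^{1/2}\ge v_l\ge0$ and $v:=(\sum_lv_l^2)^{1/2}>0$. Then
\[
\E\Big[\Big(\sum_l|e^{\mathrm id_l}-1|^2\Big)^{-1/4}\Big]\le C(1+v^{-1/2}),
\]
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
We may discard the indices with $v_l=0$. The density $f_l$ of $d_l$ is log-concave and symmetric
about $d_l^0$. By Ball's theorem \cite{Ball}, every hyperplane section of the unit cube has
measure at most $\sqrt2$, which gives $f_l\le1/v_l$. Since $f_l$ is unimodal,
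$\sum_{m\in\mathbb Z}f_l(y+2\pi m)\le2/v_l+1$ for every $y$. Let $\bar v_l=v_l\wedge1$. As
$|e^{\mathrm iy}-1|\ge\frac2\pi\operatorname{dist}(y,2\pi\mathbb Z)$, the event
$B_l=\{|e^{\mathrm id_l}-1|\le u\bar v_l\}$ has probability at most $Cu$, for every $u>0$. By
Markov's inequality, $\sum_l\bar v_l^2\mathbf 1_{B_l}\le\frac12\sum_l\bar v_l^2$ outside an event
of probability $2Cu$. Outside that event,
\[
\sum_l|e^{\mathrm id_l}-1|^2\ge\frac{u^2}2\sum_l\bar v_l^2\ge\frac{u^2}2(v\wedge1)^2 .
\]
Integrating this tail bound gives the statement.
\end{proof}

\end{document}
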